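# Partial regularity of minimizers in planar nonlinear elasticity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that minimizers of planar elastic energies that blow up as the Jacobian tends to zero are smooth, with positive Jacobian, on an open set of full measure. No a priori condition is imposed on the minimizer. The result covers $|F|^p+(\det F)^{-q}$ for all $p\ge2$, $q>0$, and the standard compressible neo-Hookean energy. The proof resembles a turnpike argument from optimal control. Its main step is to prove an analogue of the controllability that this argument requires.

## 1. Introduction

Let $\mathbb M_+$ be the set of $2\times2$ matrices with positive determinant, and write $J_u=\det\nabla u$. In nonlinear elasticity one minimizes $\int_\Omega W(\nabla u)$, where $W=\infty$ outside $\mathbb M_+$ and $W(F)\to\infty$ as $\det F\to0$. Ball [2] proved that minimizers exist for coercive polyconvex $W$. Their regularity is one of the open problems in [3, §2.3], and even regularity almost everywhere has remained open. The obstacle is that the usual cut-off comparison maps can have infinite energy.

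### Previous results

- Evans [7] and Acerbi–Fusco [1] proved partial regularity for strongly quasiconvex integrands. These theorems and their extensions, such as [12], require a finite integrand.
- Fuchs–Seregin [10] proved partial regularity for minimizers of finite approximations of $\frac12|F|^2+h(\det F)$. The conclusion does not pass to the limit.
- Bauman–Owen–Phillips [4] obtained positivity of the Jacobian and higher regularity for equilibria assumed to be $C^{1,\beta}$.
- Foss [9] proved partial regularity for $p>8$ and the barrier $(\det F)^{-2}$. He assumed an equi-integrability property of the minimizer that was not known to hold. Bevan [5] proved Hölder continuity for a logarithmic barrier, assuming that the minimizer has "positive twist".
- In 2026, Guerra–Tione [13] proved smoothness off a discrete set for conformally invariant, frame-indifferent polyconvex integrands. These are finite at $\det F=0$. They also constructed a singular minimizer $\mathbb R^2\to\mathbb R^6$ of a smooth strongly polyconvex integral [14].

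### The result

Fix $p\ge2$. Let $h:(0,\infty)\to[1,\infty)$ be continuous and doubling, meaning that $h(s)\le Ch(t)$ whenever $t/2\le s\le2t$. Assume **one** of the following:

**(a)** $h$ is nonincreasing;

**(b)** $h(t)\le C\log(e/t)$ for $t\le1$.

Put $V(F)=|F|^p+h(\det F)$ on $\mathbb M_+$. Let $W\in C^2(\mathbb M_+)$, and set $V=W=\infty$ outside $\mathbb M_+$. We assume:

**(W1)** $C^{-1}V-C\le W\le CV$.

**(W2)** For each compact $\mathcal K\subset\mathbb M_+$ there is $\gamma>0$ such that, for all $A\in\mathcal K$, squares $Q$ and $\varphi\in W^{1,p}_0(Q;\mathbb R^2)$,
$$\int_Q\big(W(A+\nabla\varphi)-W(A)\big)\ge\gamma\int_Q|\nabla\varphi|^2 .$$

Let $\Omega\subset\mathbb R^2$ be open. A *local minimizer* is a map $u\in W^{1,p}_{\rm loc}(\Omega;\mathbb R^2)$ with $W(\nabla u)\in L^1_{\rm loc}$ that minimizes the energy in $u+W_0^{1,p}(Q)$ for every square $Q\Subset\Omega$.

**Theorem 1.** *For every local minimizer $u$ there is an open set $\Omega_0\subset\Omega$ with $|\Omega\setminus\Omega_0|=0$ such that $u\in C^{1,\alpha}_{\rm loc}(\Omega_0)$ for all $\alpha<1$, and $J_u>0$ at every point of $\Omega_0$. The Euler–Lagrange system holds weakly in $\Omega_0$. If $W\in C^\infty(\mathbb M_+)$, then $u\in C^\infty(\Omega_0)$.*

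By Jensen's inequality, the hypotheses hold for
$$|F|^p+(\det F)^{-q}\qquad\text{and}\qquad \tfrac\mu2|F|^2-\mu\log\det F+\tfrac\lambda2(\det F-1)^2,$$
where $p\ge2$, $q,\mu>0$ and $\lambda\ge0$. These fall under (a) and (b) respectively.

To my knowledge, this is the first unconditional partial regularity theorem for such energies. I do not claim that $\Omega_0=\Omega$. Energies that combine a power barrier with growth faster than $(\det F)^{p/2}$ at infinity are not covered.

Theorem 1 follows from an exponential turnpike estimate. Let $Q_r(x)=x+(-r,r)^2$ and $Q_r=Q_r(0)$, and write $\langle\cdot\rangle_B$ for the mean over $B$. Define
$$G_A(F)=\min\{1,|F-A|^2\}\,V(F),\qquad G=G_I,\qquad \mathcal E(x,r,A)=\langle G_A(\nabla u)\rangle_{Q_r(x)} .$$

**Theorem 2.** *Given a compact $\mathcal K\subset\mathbb M_+$ and $\alpha\in(0,1)$, there are $\varepsilon_*,C>0$ with the following property. Let $u$ be a local minimizer, $Q_R(x)\Subset\Omega$, $A\in\mathcal K$ and $\mathcal E_0:=\mathcal E(x,R,A)<\varepsilon_*$. Then there is $A_x\in\mathbb M_+$ with $|A_x-A|^2\le C\mathcal E_0$ and*
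$$\mathcal E(x,Re^{-t},A_x)\le Ce^{-2\alpha t}\mathcal E_0\qquad(t\ge0).$$

### Method

Esteve-Yagüe, Geshkovski, Pighin and Zuazua [6] prove turnpike estimates without the optimality system. They select good times by averaging, splice in trajectories steered exactly to and from the steady state, compare costs, and bootstrap. They assume that steering is possible with cost proportional to the deviation.

This scheme resembles our argument in elasticity, where the usual Euler–Lagrange system is not known to hold. In this analogy, time is the negative logarithm of the radius, and the steady states are affine maps. The steering assumption corresponds to Proposition 5, which plays the role of Luckhaus's lemma [16] for harmonic maps.

The main new ingredient is the extension result, Proposition 4. Like Kovalev's work [15], it starts from a Riemann map and Beurling–Ahlfors averaging. We also use Lipschitz truncation, in the spirit of Acerbi–Fusco, and the standard blow-up argument of [7].

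## 2. Preliminaries

We write $M$ for the centered maximal operator, and $\approx$ for two-sided bounds with positive constants. After adding a constant to $W$, we may assume $W\approx V$. Put
$$W_A(F)=W(F)-W(A)-DW(A):(F-A).$$
We have $G_A\approx|F-A|^2$ near $A$, and $G_A\approx V$ away from $A$. Hence, for $A,A'$ in a compact subset of $\mathbb M_+$, $F\in\mathbb M_+$ and $|H-I|\le\frac12$,
$$|F-A|^2+|F-A|^p\le CG_A(F),\qquad G_A(F)\approx G(A^{-1}F),\tag{1}$$
$$G_{A'}(F)\le C\big(G_A(F)+|A-A'|^2\big),\qquad G(FH)\le C\big(G(F)+|H-I|^2\big),\tag{2}$$
$$|W_A(F)|\le CG_A(F),\qquad G_A(F)\le C\big(W_A(F)+C|F-A|^2\big).\tag{3}$$

A planar $W^{1,2}_{\rm loc}$ map with $J_u>0$ a.e. is continuous [18]. Let $T$ be a relatively compact open subset of its domain. The degree formula [8] states that
$$\int_T\varphi(u)J_u=\int\varphi(y)\deg(u,T,y)\,dy\qquad\text{for }\varphi\in C_c(\mathbb R^2\setminus u(\partial T)).$$
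In particular, $\deg(u,T,y)\ge1$ for $y\in u(T)\setminus u(\partial T)$.

**Lemma 3.** *For such $u$ and $T$:*

*(i) $u(\overline T)$ lies in the convex hull of $u(\partial T)$.*

*(ii) Suppose that $\deg(u,T,\cdot)=1$ on an open set $T'$ disjoint from $u(\partial T)$. Then $\int_{T\cap u^{-1}(B)}J_u=|B|$ for Borel sets $B\subset T'$. Moreover, $\mathcal H^1$-almost every point of $T'$ has exactly one preimage in $T$.*

*Proof.* The degree vanishes outside the convex hull, which gives (i). The identity in (ii) is the degree formula.

Fibres over $T'$ are nonempty and compact. They are connected, since two separated pieces would each contribute at least $1$ to the degree. Let $N\subset T'$ be the $F_\sigma$ set of points whose fibre is not a singleton.

Take countable dense families of horizontal and vertical lines along which $u$ is locally absolutely continuous. Every nondegenerate continuum meets one of these lines. Thus $N$ is covered by countably many rectifiable curves, so $|N|=0$. It follows that $|T\cap u^{-1}(N)|=0$. We may therefore choose the lines again so that they also meet $T\cap u^{-1}(N)$ in sets of length zero. Absolute continuity now gives $\mathcal H^1(N)=0$. ∎

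We use Koebe's theorems and the following fact [17, Corollary 4.18].

**(P)** Let $f$ be univalent on the unit disc $\mathbb D$, and let a boundary arc have harmonic measure at least $\kappa$ from $z$. Then some hyperbolic ray from $z$ to this arc has an image of length at most $C(\kappa)\operatorname{dist}(f(z),\partial f(\mathbb D))$.

## 3. Filling a Jordan curve

The next proposition assumes no regularity of $\partial U$. The map $w$ need not have positive Jacobian.

**Proposition 4.** *Let $K\ge1$, let $U$ be a Jordan domain with $\operatorname{diam}U\le K$, and put $d=\operatorname{dist}(\cdot,\partial U)$. Let $O$ be an open set containing the closed $2K$-neighbourhood of $U$. Let $w\in W^{1,p}(O;\mathbb R^2)$ be continuous, and let $m$ be measurable with $0<m\le1$ a.e. in $U$. Assume:*

*(F1) $w(U)\subset\mathbb D$, the map $w:\partial U\to\partial\mathbb D$ is an orientation-preserving homeomorphism, and $w(x_0)=0$ for some $x_0\in U$ with $d(x_0)\ge1/K$;*

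*(F2) $\operatorname{diam}w(\overline T)\le K\operatorname{diam}w(\partial T)$ for every domain $T\Subset O$ whose closure meets $\partial U$;*

*(F3) $\int_{U\cap\{|w-y|\le r\}}m\le Kr^2$ for all $y\in\partial\mathbb D$ and $r>0$.*

*Put $\mathcal M=M(|\nabla w|1_O)$, $\delta=1-|w|$ and $L=1+\int_U\mathcal M^2$. Then there is a homeomorphism $v:\overline U\to\overline{\mathbb D}$, locally Lipschitz in $U$, with $v=w$ on $\partial U$, $J_v>0$ a.e., and*
$$\int_UV(\nabla v)\le C(K,p,h)\int_U\Big(\mathcal M^p+h(m)\,(L/\delta)^{1/8}\Big).$$

*Proof.* By doubling, there is $q\ge1$ with $h(\lambda t)\le C\lambda^{-q}h(t)$ for $0<\lambda\le1$. Fix $\nu=1/(32q)$. We construct $v$ in the form $e^{iX-Y}$.

**Step 1. Oscillation of $w$.** For $x\in U$ and $\rho\ge d(x)$,
$$\operatorname{diam}w\big(\overline U\cap\overline B(x,\rho)\big)\le C\rho\,\mathcal M(x).\tag{4}$$
Indeed, we may assume $\rho\le K$. For a.e. $\rho'\in(\rho,2\rho)$, condition (F2) bounds the left side by $K\int_{\partial B(x,\rho')}|\nabla w|$. Averaging in $\rho'$ gives (4). In particular, on $U$,
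$$\delta\le Cd\,\mathcal M,\qquad \mathcal M\ge c.\tag{5}$$

Let $\Psi:\overline{\mathbb D}\to\overline U$ be a Riemann map with $\Psi(0)=x_0$. For $s\in\mathbb R$ and $t\ge0$, put
$$\Phi(s,t)=\Psi(e^{is-t}),\qquad \omega=w\circ\Phi .$$
Then $\omega(s,0)=e^{ig(s)}$, where $g$ is an increasing homeomorphism with $g(s+2\pi)=g(s)+2\pi$. Koebe's theorems give $t|\Phi'|\approx d(\Phi)\ge ct^2$ for $t\le2$, and $|\Psi'(e^{is-t})|\approx d(\Phi)\approx1$ for $t\ge1$.

Define
$$D(s,t)=\operatorname{diam}\omega\big([s-2t,s+2t]\times[0,2t]\big)\in(0,2].$$
Then $D\to0$ uniformly as $t\to0$, and $g(s+t)-g(s-t)\le\pi D(s,t)$ for $t\le1$. We claim that
$$D(s,\tau)\le C(\tau/t)^2\,d(x)\mathcal M(x)\qquad\text{for }x=\Phi(s,t),\quad 0<t\le1,\quad\tau\ge t.\tag{6}$$

For $\tau\ge\frac14$ this follows from (5) and $d(x)\ge ct^2$. For $\tau<\frac14$, consider the two open squares of side $4\tau$ centred at $(s\pm4\tau,2\tau)$. The map $\Phi$ is univalent on each. Use (P) to join each centre to the bottom side of its square, and join the two centres horizontally.

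The image of this path is a crosscut $\Gamma$ of $U$. By (P) and Koebe's growth theorem, $\Gamma\subset B(x,C(\tau/t)^2d(x))$. It divides $U$ into two Jordan domains. One contains $x_0$, and the closure of the other contains the $\Phi$-image of the box defining $D(s,\tau)$.

Let $\eta=\operatorname{diam}w(\Gamma)$. One of the two arcs of $\partial U$ cut off by $\Gamma$ is mapped by $w$ into a half-circle. The boundary of the corresponding domain therefore has a $w$-image of diameter at most $2\eta$. By (F2), the closure of that domain has a $w$-image of diameter at most $2K\eta$. If the domain contains $x_0$, then $2K\eta\ge1$. So in either case $D(s,\tau)\le4K\eta$, and (4) gives (6).

**Step 2. Spreading the boundary values.** The function $g$ may be almost constant on long intervals. At height $y$ we replace it by a function $g_y$ that leaves enough horizontal room.

Consider the measure $\mathfrak m=(m+L^{-1}\mathcal M^2\delta^2)\,dx$ on $U$. By (F3),
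$$\mathfrak m\{|w-\zeta|\le r\}\le(K+1)r^2\qquad(\zeta\in\partial\mathbb D).\tag{7}$$
In particular $\mathfrak m(U)\le C$. Pull $\mathfrak m$ back by $\Phi$ to a periodic measure on the half-plane, and set
$$\beta_r(\xi)=\int_{\{|s-\xi|\le6t,\ t\le2,\ |\omega(s,t)-e^{ig(\xi)}|\le r\}}\frac{d\mathfrak m(s,t)}{t}.$$
This function is periodic in $\xi$, nondecreasing in $r$, and independent of $r$ for $r\ge2$. For $t\le1$ put
$$a(s,t)=\mathfrak m\big([s-t,s+t]\times[t/2,2t]\big)\in(0,C].$$
Directly from the definitions,
$$\beta_r(\xi)\ge\frac{a(s,t)}{2t}\qquad\text{if }|\xi-s|\le2t\text{ and }r\ge D(s,t).\tag{8}$$

For $y=2^{-k}$ with $k\ge0$, cut $\mathbb R$ at the points of $g^{-1}(2\pi y\mathbb Z)$. By Fubini and (7), the integral of $\beta_{2y}+y^2$ over each piece is at most $Cy^2$. On each piece, let $g_y$ be the absolutely continuous function that agrees with $g$ at the endpoints and whose derivative is a constant multiple of $\beta_{2y}+y^2$. That multiple is at least $c/y$.

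Interpolate linearly in $y$ between dyadic values, and put $g_y=g_1$ for $y\ge1$. Then $g_y(s)-s$ is periodic, $g_y'>0$ a.e., and
$$|g_y-g|\le2\pi y,\qquad|\partial_yg_y|\le C,\qquad g_y'\ge c\,\beta_y/y,\qquad g_1'\ge c.\tag{9}$$
Put $\Xi(s,t,y)=\frac1{2t}\int_{s-t}^{s+t}g_y$. This is $C^1$ in $(s,t)$, and
$$\Xi_s=\frac1{2t}\int_{s-t}^{s+t}g_y',\qquad \Xi_s-|\Xi_t|\ge\frac12\int_{-1}^1(1-|\xi|)\,g_y'(s+t\xi)\,d\xi>0.\tag{10}$$

**Step 3. The height function.** Call a function $f$ *cone-increasing* if $f(s,t)\le f(s',t')$ whenever $|s-s'|\le t'-t$. With $\psi(b)=(b/(1+b))^\nu$, define
$$b(s,t)=\int_{s-t}^{s+t}\beta_{D(s,t)}(\xi)\,d\xi,\qquad P=D\,(1+\psi(b)),$$
$$Y_0(s,t)=\sup_{\kappa\ge1}\kappa^{-2}P(s,\kappa t),\qquad Y=Y_0+\min\{t,t^2\}.$$
The functions $D,b,P,Y_0,Y$ are cone-increasing, and $D\le P\le Y_0\le4$. For $t\le1$ we have $a\le b\le C$.

The function $t^{-2}Y_0=\sup_{\tau\ge t}\tau^{-2}P(s,\tau)$ is nonincreasing in $t$. Together with cone monotonicity, this makes $Y_0$ locally Lipschitz, with
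$$|\partial_sY_0|\le\partial_tY_0\le2Y_0/t.\tag{11}$$
Moreover $Y\to0$ uniformly as $t\to0$. By (5) and (6),
$$Y\le C\min\{1,\,d\,\mathcal M\}\qquad(t\le1),\tag{12}$$
where $d$ and $\mathcal M$ are evaluated at $\Phi(s,t)$.

At almost every point with $t<1$, at least one of the following holds:
$$\text{(I)}\quad Y_t\ge Y/t;\qquad\qquad\text{(II)}\quad Y\le4D\ \text{ and }\ Y_t-|Y_s|\ge D\,\psi'(b)\,a/t .$$
To see this, take a point where $Y_0$ is differentiable and $P(s,\cdot)$ is continuous.

- If $Y_0>P$, then $t^{-2}Y_0$ is locally constant in $t$. Hence $Y_t=2Y/t$.
- If $Y_0=P\le t^2$, then $Y_t\ge2t\ge Y/t$.
- If $Y_0=P>t^2$, then $Y\le2P\le4D$. By (8), for $0<\eta<t/2$,
$$Y_0(s\pm\eta,t+\eta)\ge P(s\pm\eta,t+\eta)\ge D\,\big(1+\psi(b+\eta a/t)\big),$$
where $D,b,a$ are evaluated at $(s,t)$. Equality holds at $\eta=0$, and differentiating there gives (II).

**Step 4. The map.** Set
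$$X(s,t)=\Xi\big(s,t,Y(s,t)\big),\qquad v\circ\Phi=e^{iX-Y},\qquad v(x_0)=0.$$
The function $Y$ increases strictly from $0$ to $\infty$ in $t$, so its level sets are periodic $1$-Lipschitz graphs over the $s$-axis. By (10), $X$ increases strictly along each graph, and it gains $2\pi$ per period. Also $|X-g(s)|\le CY$ for $t\le1$. Thus $v$ extends to a homeomorphism $\overline U\to\overline{\mathbb D}$ that equals $w$ on $\partial U$.

The terms containing $\Xi_y$ cancel in the Jacobian $\mathcal J$ of $(X,Y)$. Hence, a.e.,
$$\mathcal J=\Xi_sY_t-\Xi_tY_s\ \ge\ \max\big\{(\Xi_s-|\Xi_t|)\,Y_t,\ \ \Xi_s\,(Y_t-|Y_s|)\big\}.$$

Let $t<1$. Since $Y\ge D$, estimates (8)–(10) give
$$\Xi_s-|\Xi_t|\ge\frac{ca}{tY},\qquad \Xi_s\ge\frac{cb}{tY}.$$
In case (I) we obtain $t^2\mathcal J\ge ca$. In case (II) we obtain $t^2\mathcal J\ge c\,a\,b\,\psi'(b)\ge c\,a\,b^\nu$. So in both cases
$$t^2\mathcal J\ge c\,a^{1+\nu}.$$
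By (9), $t\,\Xi_s\le CD+CY\le CY$. With (11), this gives $t(|\nabla X|+|\nabla Y|)\le CY$.

For $t>1$ we have $X=\Xi(s,t,1)$, $\Xi_s\approx1$, $Y_t-|Y_s|\ge1$, $|\nabla Y|\le C$ and $0\le Y-t\le4$. Therefore $|\nabla v|\le C$ and $J_v\ge c$ on this part of $U$.

Take a Whitney family of balls $B=B(x,c_0d(x))$ with bounded overlap, such that the balls $\frac12B$ cover $U$. Put $a_B=\mathfrak m(B)$. If $c_0$ is small, Koebe's theorem gives $a(s,t)\ge a_B$ whenever $\Phi(s,t)\in B$ and $t\le1$. Using (5), (12) and the estimates for $\Phi'$, we conclude that
$$|\nabla v|\le C\min\{\mathcal M,1/d\},\qquad J_v\ge c\,a_B^{1+\nu}/d^2\qquad\text{a.e. in }B.\tag{13}$$

**Step 5. The energy.** By (5) and the definition of $\mathfrak m$, we have $a_B\ge cd^2\langle m\rangle_B$ and $a_B\ge cL^{-1}\langle\delta^4\rangle_B$. Markov's inequality gives a set $B'\subset B$ with $|B'|\ge|B|/3$ such that
$$a_B\ge cd^2m(x'),\qquad a_B\ge c\,\delta(x')^4/L\qquad(x'\in B').\tag{14}$$
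It suffices to show that
$$h(J_v)\le C\,h(m(x'))\,\big(L/\delta(x')\big)^{1/8}\qquad\text{a.e. in }\tfrac12B,\ \text{ for }x'\in B'.\tag{15}$$
Indeed, the proposition then follows by averaging over $B'$ and summing over the balls.

*Case (a).* By (13) and (14), $J_v\ge c\,m(x')(\delta(x')^4/L)^\nu$. Monotonicity of $h$ and the choice of $\nu$ give (15).

*Case (b).* Here we first modify $v$ so that its Jacobian is also bounded above. On $\overline{\mathbb D}$ define
$$\vartheta(y)=\inf_{x\in U}\big(d(x)^2+|y-v(x)|\big).$$
This function is $1$-Lipschitz, at most $C$, and satisfies $\vartheta\circ v\le d^2$. Also $\vartheta(0)\ge c$, because $|v|\le e^{-5}$ forces $t\ge1$.

By (13), $v$ is quasiconformal on $B$, and $|\nabla v^{-1}|\le Cd/a_B^2$ on $v(B)$. Hence $v(B)\supset B(v(x),ca_B^2)$ for $x\in\frac12B$. It follows that
$$\vartheta\circ v\ge c\min\{d^2,a_B^2\}\qquad\text{on }\tfrac12B.$$
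Define
$$\Theta(\rho e^{i\phi})=e^{i\phi}\,\frac{\int_0^\rho\vartheta(re^{i\phi})\,dr}{\int_0^1\vartheta(re^{i\phi})\,dr}.$$
The modulus of $\Theta$ is $\approx\rho$. Its radial derivative is $\approx\vartheta$, and its angular derivative is $O(\rho)$. Thus $\Theta$ is a $C$-Lipschitz homeomorphism of $\overline{\mathbb D}$ that fixes the boundary, and $J_\Theta\approx\vartheta$.

Replace $v$ by $\Theta\circ v$. The gradient bound persists, and now $ca_B^4\le J_v\le C$ on $\frac12B$. By (b), $h(J_v)\le C(1+\log^+(1/a_B))$. Together with (14) and $h\ge1$, this gives (15). ∎

## 4. Steering to and from the identity

**Proposition 5.** *Let $0<r<s\le1$ and $\mathcal A=Q_s\setminus\overline Q_r$. There is $\varepsilon_0=\varepsilon_0(r,s,p,h)>0$ with the following property. Suppose that $u\in W^{1,p}(Q_s;\mathbb R^2)$, $J_u>0$ a.e., and*
$$\varepsilon:=\int_{\mathcal A}\Big(G(\nabla u)+\frac{|u-\mathrm{id}|^2}{(s-r)^2}\Big)\le\varepsilon_0 .$$
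*Then there are $u^+\in\mathrm{id}+W_0^{1,p}(Q_s)$ and $u^-\in u+W_0^{1,p}(Q_s)$ such that $u^+=u$ and $u^-=\mathrm{id}$ on $Q_r$, and*
$$\int_{\mathcal A}G(\nabla u^\pm)\le C\varepsilon .$$
*The constant $C$ depends only on $p$ and $h$.*

*Proof.* Constants denoted $C'$ may also depend on $r,s$. We decrease $\varepsilon_0$ when needed. Define the frames
$$\mathcal A_j=\Big\{x:\ \big||x|_\infty-\tfrac{r+s}2\big|<2^{-j-1}(s-r)\Big\}.$$

**Step 1. A reduction.** Let $\zeta\in C_c^\infty(\mathcal A)$ be a cutoff equal to $1$ on $\mathcal A_1$, with $|\nabla\zeta|\le C/(s-r)$. Put $\varphi=\zeta(u-\mathrm{id})$. For a small absolute constant $\eta$, let $E_0=\{M|\nabla\varphi|\le\eta\}$.

The set $E_0$ is closed, and its complement has measure at most $C\varepsilon/\eta^2$. For small $\varepsilon$ it contains $\mathbb R^2\setminus\mathcal A$. The map $\varphi$ is $C\eta$-Lipschitz on $E_0$. Let $\phi$ be a $C\eta$-Lipschitz extension of $\varphi|_{E_0}$, and put $f=\mathrm{id}+\phi$. Then $f$ is a bi-Lipschitz map of the plane, equal to the identity outside $\mathcal A$. Also $\int|\nabla\phi|^2\le C\varepsilon$, and Morrey's inequality gives $\|\phi\|_\infty\le C\varepsilon^{1/4}$.

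We claim that
$$|u(x)-f(x)|\le C\eta^{1/3}\operatorname{dist}(x,E_0)\qquad\text{for }x\in f^{-1}(\overline{\mathcal A}_2).$$
Let $x'\in E_0$ be nearest to $x$. We may assume $\rho=|x-x'|>0$. For small $\varepsilon$ we have $B(x',2\rho)\subset\mathcal A_1$. Poincaré's inequality on dyadic balls about $x'$ gives
$$\big\langle|\varphi-\varphi(x')|+\rho|\nabla\varphi|\big\rangle_{B(x',2\rho)}\le C\eta\rho .$$
Put $\kappa=\eta^{1/3}$. On some circle about $x$ with radius in $(\kappa\rho,2\kappa\rho)$, it follows that
$$\sup|\varphi-\varphi(x')|\le C\eta\rho/\kappa^2=C\kappa\rho.$$
So $u$ maps this circle into $B(f(x),C\kappa\rho)$, and Lemma 3(i) proves the claim.

By (2), it suffices to construct the two maps for $u\circ f^{-1}$ and then compose them with $f$. Fix $\eta$ small, rename $u\circ f^{-1}$ as $u$, and put $E=f(E_0)$. We now have
$$\int_{\mathcal A}G(\nabla u)+|\mathbb R^2\setminus E|\le C\varepsilon,\qquad|u(x)-x|\le10^{-3}\operatorname{dist}(x,E)\ \text{ on }\overline{\mathcal A}_2.\tag{16}$$
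In particular $|u-\mathrm{id}|\le C\sqrt\varepsilon$ on $\overline{\mathcal A}_2$. Thus Lemma 3(ii) applies with $T=\mathcal A_2$ and $T'=\mathcal A_3$. All preimages below are taken in $\mathcal A_2$.

**Step 2. A good slice.** Choose a rectangle $R=(-a_1,b_1)\times(-a_2,b_2)$ at random. Take the four parameters independent and uniformly distributed within $2^{-5}(s-r)$ of $(r+s)/2$. Then $\partial R\subset\mathcal A_4$. For every $y$, the expectation of $\operatorname{dist}(y,\partial R)^{-1/2}$ is at most $C'$.

By Fubini, Markov's inequality and Lemma 3(ii), we can fix $R$ so that its corners lie in $E$, every point of $\partial R$ has exactly one $u$-preimage, and
$$\mathcal H^1(\partial R\setminus E)+\int_{\mathcal A}G(\nabla u)\operatorname{dist}(u,\partial R)^{-1/2}\le C'\varepsilon.\tag{17}$$
Put $Z=\partial R\cap E$. The components of $\partial R\setminus Z$ are segments, which we call *gaps*. Their lengths satisfy $\sum\ell_k\le C'\varepsilon$.

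**Step 3. A preliminary interpolation.** Let $\sigma$ be the signed distance to $\partial R$. Take it positive outside $R$ to construct $u^+$, and positive inside $R$ to construct $u^-$. Let $\rho=\operatorname{dist}(\cdot,Z)$, and put $\theta=\sigma/\rho$ off $Z$. Since $|\sigma|\le\rho$,
$$|\theta(x')-\theta(x)|\le2|x'-x|/\rho(x).\tag{18}$$
On each gap erect an open isosceles triangle $\Delta_k$ with base angles $\pi/6$, on the side $\sigma>0$. These triangles are disjoint and cover $\{0<\theta<\frac12\}$. On their slanted sides, $\theta\ge\frac12$.

Choose a smooth $\chi:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,\frac15]$ and to $0$ on $[\frac3{10},\infty)$. Put
$$w=\mathrm{id}+\chi(\theta)(u-\mathrm{id})\ \text{ off }Z,\qquad w=\mathrm{id}\ \text{ on }Z,\qquad S=\{\tfrac15\le\theta\le\tfrac3{10}\}.$$
By (16) and (18), $w$ is continuous and lies in $W^{1,p}$, with $|\nabla w|\le|\nabla u-I|+C$. It has the required values on $Q_r$ and near $\partial Q_s$. Outside $S$ it equals $u$ or the identity, so it needs repair only on $S$. On $\mathcal A_2\setminus Z$,
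$$|w-\mathrm{id}|\le10^{-3}\rho,\qquad|\theta\circ w-\theta|\le2\cdot10^{-3},\tag{19}$$
and the same bounds hold for $u$.

Fix $\Delta=\Delta_k$ and $\ell=\ell_k$, and let $z$ be an endpoint of the gap. By (19), a point of $Z$ or of a slanted side is its own unique $w$-preimage. For a point of the gap, the $w$-preimages and $u$-preimages coincide. Hence $w$ maps the compact set $w^{-1}(\partial\Delta)\subset B(z,2\ell)$ homeomorphically onto $\partial\Delta$. Let $U=U_k$ be the inside of this Jordan curve.

The set $B(z,3\ell)\setminus\overline U$ is connected. Its image avoids $\partial\Delta$ and contains points outside $\overline\Delta$, so it lies outside $\overline\Delta$. On the other hand, $\deg(w,B(z,3\ell),\cdot)=1$ on $\Delta$ by (19). It follows that $w(U)=\Delta$, that $U=w^{-1}(\Delta)$, and that $w|_{\partial U}$ preserves orientation. In particular, the sets $U_k$ are disjoint. By (19), they cover $S$.

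**Step 4. The hypotheses of Proposition 4.** On $U$, let $m=\min\{1,J_u\}$ where $\theta<\frac15$, and let $m=1$ elsewhere. Rescale the domain and target by $1/\ell$. Then postcompose with an orientation-preserving bi-Lipschitz map of the plane that takes the rescaled triangle to $\mathbb D$ and its incentre to $0$. We check (F1)–(F3), with $O$ the rescaled $\mathcal A_2$ and $K$ absolute, working in the original variables.

*(F1).* This follows from Step 3 and the bound $|w-\mathrm{id}|\le2\cdot10^{-3}\ell$ on $\overline U$.

*(F2).* Let $T\Subset\mathcal A_2$ be a domain whose closure meets $\partial U$. If $\overline T$ avoids $S\cup Z$, then $w=u$ on all of $\overline T$ or $w=\mathrm{id}$ on all of $\overline T$, and Lemma 3(i) applies. Suppose instead that $\overline T$ meets $S\cup Z$. On $\partial U\setminus Z$ we have $|\theta|\le2\cdot10^{-3}$ or $\theta\ge\frac12$. So (18) gives $\rho\le12\operatorname{diam}T$ on $\overline T$. Then (19) yields $\operatorname{diam}w(\overline T)\le2\operatorname{diam}w(\partial T)$.

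*(F3).* On $\{\theta<\frac15\}$ use Lemma 3(ii). On $\{\theta>\frac3{10}\}$ the map $w$ is the identity. For $x\in S$ and $y\in\partial\Delta$, (18) gives $|x-y|\ge\rho(x)/10$, and hence $|x-y|\le2|w(x)-y|$. Thus, for all $t>0$,
$$\int_{U\cap\{|w-y|\le t\}}m\le Ct^2.\tag{20}$$

Let $\mathcal M=M(|\nabla w|1_{\mathcal A_2})$. In the rescaled problem, $L\le C\ell^{-2}$ and $\delta\approx\operatorname{dist}(w,\partial\Delta)/\ell$. Apply Proposition 4 and return to the original variables, using that $h$ is doubling. We obtain $v_k\in C(\overline U)\cap W^{1,p}(U)$ with $v_k=w$ on $\partial U$ and
$$\int_UV(\nabla v_k)\le C\int_U\mathcal M^p+C\int_Uh(m)\,\big(\ell\operatorname{dist}(w,\partial\Delta)\big)^{-1/8}.\tag{21}$$
By continuity up to the boundary, $v_k-w\in W_0^{1,p}(U)$.

**Step 5. The total cost.** By the maximal theorem, (1) and (16),
$$\sum_k\int_{U_k}\mathcal M^p\le C\sum_k\ell_k^2+C\int_{\mathcal A}|\nabla u-I|^p\le C'\varepsilon^2+C\varepsilon .$$
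We split the last integral in (21) into two parts.

Where $m\ge\frac12$, we have $h(m)\le Cm$. By (20), the integral of $m$ over $U\cap\{\operatorname{dist}(w,\partial\Delta)\le t\}$ is at most $C\ell t$ for $t\le\ell$. This part therefore contributes at most $C\ell^{7/4}$.

Where $m<\frac12$, we have $\theta<\frac15$, $w=u$ and $h(m)\le CG(\nabla u)$. By (18) and (19),
$$\operatorname{dist}(w,\partial\Delta)\ge\tfrac18\operatorname{dist}(u,\partial R),\qquad\ell\ge\operatorname{dist}(u,\partial R).$$
So the integrand is at most $C\ell^{1/4}G(\nabla u)\operatorname{dist}(u,\partial R)^{-1/2}$.

Summing over $k$ and using (17), we find
$$\sum_k\int_{U_k}V(\nabla v_k)\le C\varepsilon+C'\varepsilon^{5/4}.$$
Define $u^\pm=w+\sum_k1_{U_k}(v_k-w)$. The series converges in $W_0^{1,p}(\mathcal A_2)$. Outside $\bigcup U_k$, the gradient of $u^\pm$ equals $\nabla u$ or $I$ a.e. Finally, choose $\varepsilon_0$ so that $C'\varepsilon_0^{1/4}\le1$. ∎

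## 5. Comparison and bootstrap

**Proposition 6.** *For each compact $\mathcal K\subset\mathbb M_+$ there is $C_*$ with the following property. For every $\tau\in(0,\frac14)$ there is $\varepsilon_\tau>0$ such that, if $u$ is a local minimizer, $Q_R(x)\Subset\Omega$, $A\in\mathcal K$ and $\mathcal E_0=\mathcal E(x,R,A)<\varepsilon_\tau$, then some $A'\in\mathbb M_+$ satisfies*
$$|A'-A|^2\le C_*\mathcal E_0,\qquad\mathcal E(x,\tau R,A')\le C_*\tau^2\mathcal E_0 .$$

*Proof.* The case $\mathcal E_0=0$ is trivial. Rescale to $Q_1$ and argue by contradiction. It suffices to consider minimizers $u_j$ and matrices $A_j\to A$ in $\mathcal K$ with
$$0<\lambda_j^2:=\langle G_{A_j}(\nabla u_j)\rangle_{Q_1}\to0,$$
and to prove the conclusion along a subsequence, with a constant depending only on $W$ and $\mathcal K$.

Choose $c_j$ so that $z_j=(u_j-A_jx-c_j)/\lambda_j$ has mean zero. By (1), a subsequence converges to some $z$, weakly in $W^{1,2}(Q_1)$ and strongly in $L^2$, with $\|z\|_{W^{1,2}}\le C$.

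**The limit equation.** Condition (W2) implies the Legendre–Hadamard condition, uniformly on compact subsets of $\mathbb M_+$. Therefore $t\mapsto W(F(I+t\,e_k\otimes e_l))$ is convex on $[-\frac12,\frac12]$. By doubling, it takes values in $[0,CV(F)]$. Consequently
$$\Sigma(F):=W(F)I-F^TDW(F)\qquad\text{satisfies}\qquad|\Sigma(F)|\le CV(F).$$
As in [3, 4], dominated convergence now allows us to differentiate the energy of $u_j\circ(\mathrm{id}+t\phi)^{-1}$ at $t=0$. This gives
$$\int\Sigma(\nabla u_j):\nabla\phi=0\qquad\text{for }\phi\in C_c^\infty(Q_1;\mathbb R^2).$$
For each $\eta>0$,
$$|\Sigma(F)-\Sigma(A_j)-D\Sigma(A_j)[F-A_j]|\le\eta|F-A_j|+C_\eta G_{A_j}(F).$$
Divide by $\lambda_j$, let $j\to\infty$, and then let $\eta\to0$. We obtain $\int D\Sigma(A)[\nabla z]:\nabla\phi=0$, where
$$D\Sigma(A)[\xi]=(DW(A):\xi)\,I-\xi^TDW(A)-A^TD^2W(A)[\xi].$$
The contributions of the first two terms cancel after integration by parts. Thus $\int D^2W(A)[\nabla z,\nabla(A\phi)]=0$ for all $\phi$. Since $A$ is invertible, $z$ solves an elliptic system with constant coefficients. Therefore
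$$|\nabla z(0)|+\sup_{Q_{1/2}}|\nabla^2z|\le C.\tag{22}$$

**Comparison.** Put
$$A_j'=A_j+\lambda_j\nabla z(0),\qquad L_j(x)=c_j+\lambda_jz(0)+A_j'x,$$
and abbreviate $G_j=G_{A_j'}$ and $W_j=W_{A_j'}$. By (2), $\int_{Q_1}G_j(\nabla u_j)\le C\lambda_j^2$.

Fix $\tau\le r<s\le2\tau$ and let $\mathcal A=Q_s\setminus\overline Q_r$. For large $j$, Proposition 5 applies to $L_j^{-1}\circ u_j$. Composing with $L_j$ gives maps $u_j^+\in L_j+W_0^{1,p}(Q_s)$ and $u_j^-\in u_j+W_0^{1,p}(Q_s)$. On $Q_r$ they equal $u_j$ and $L_j$ respectively, and
$$\int_{\mathcal A}G_j(\nabla u_j^\pm)\le C\varepsilon_j,\qquad\varepsilon_j:=\int_{\mathcal A}\Big(G_j(\nabla u_j)+\frac{|u_j-L_j|^2}{(s-r)^2}\Big).$$
By (W2) and (3),
$$c\int_{Q_r}G_j(\nabla u_j)\le\int_{Q_s}W_j(\nabla u_j^+)\le\int_{Q_s}W_j(\nabla u_j)+C\varepsilon_j .$$
Since $W_j-W$ is affine, minimality gives
$$\int_{Q_s}W_j(\nabla u_j)\le\int_{Q_s}W_j(\nabla u_j^-)\le C\varepsilon_j .$$
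Hence $\int_{Q_r}G_j(\nabla u_j)\le C\varepsilon_j$, with $C$ independent of $r,s,\tau$.

Define the bounded function $N(r)=\limsup_j\lambda_j^{-2}\int_{Q_r}G_j(\nabla u_j)$. Add $C\int_{Q_r}G_j(\nabla u_j)$ to both sides of the last inequality and pass to the limit, using (22). This gives
$$N(r)\le\frac C{C+1}N(s)+\frac{C_1\tau^6}{(s-r)^2}\qquad(\tau\le r<s\le2\tau),$$
where $C_1$ depends only on $W$ and $\mathcal K$. Iterating along radii with geometrically decreasing increments, as in [11, Lemma 6.1], yields $N(\tau)\le C\tau^4$. Together with $|A_j'-A_j|\le C\lambda_j$, this is the required conclusion. ∎

**Proof of Theorem 2.** Let $\mathcal K'\subset\mathbb M_+$ be a compact neighbourhood of $\mathcal K$, and let $C_*$ be its constant from Proposition 6. Choose $\tau\in(0,\frac14)$ with $C_*\tau^2\le\tau^{2\alpha}$. If $\varepsilon_*$ is small, induction gives matrices $A_n$ with $A_0=A$ and
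$$\mathcal E(x,\tau^nR,A_n)\le\tau^{2\alpha n}\mathcal E_0,\qquad|A_{n+1}-A_n|^2\le C_*\tau^{2\alpha n}\mathcal E_0 .$$
The second estimate keeps every $A_n$ in $\mathcal K'$, so the induction continues. It also shows that $A_n$ converges to some $A_x\in\mathcal K'$, with $|A_n-A_x|^2\le C\tau^{2\alpha n}\mathcal E_0$. By (2), the claimed decay holds at the radii $\tau^nR$, and hence at all intermediate radii. ∎

**Proof of Theorem 1.** Let $\Omega_0$ be the open set of points near which $u$ is $C^1$ with positive Jacobian. Almost every $x\in\Omega$ is a Lebesgue point of both $\nabla u$ and $V(\nabla u)$, with $A=\nabla u(x)\in\mathbb M_+$. Since
$$G_A(F)\le|V(F)-V(A)|+V(A)|F-A|,$$
we have $\mathcal E(x,R,A)\to0$ as $R\to0$.

Fix $R$ so small that Theorem 2 applies with $\mathcal K=\{A\}$ and $\alpha=\frac12$. Its hypothesis persists at all centres $x'$ near $x$. By (1) and Campanato's criterion, $\nabla u$ is Hölder continuous near $x$, and $\nabla u(x')=A_{x'}\in\mathbb M_+$. Thus $x\in\Omega_0$, and $|\Omega\setminus\Omega_0|=0$.

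At every $x\in\Omega_0$ we have $\mathcal E(x,R,\nabla u(x))\to0$, so the same argument applies with any $\alpha<1$. Small smooth variations with compact support in $\Omega_0$ keep the gradient in a compact subset of $\mathbb M_+$ on their support. Hence $\operatorname{div}DW(\nabla u)=0$ in $\Omega_0$. If $W$ is smooth, Schauder theory for Legendre–Hadamard systems gives $u\in C^\infty(\Omega_0)$. ∎
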